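\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\bj}{\mathbf j}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Exact spin diffusion in noisy Heisenberg chains]{Exact spin diffusion in noisy Heisenberg chains, and the Schr\"odinger map equation in 1D via the Leggett equation.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

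\begin{abstract}
We study the spin-$\frac12$ Heisenberg chain with white noise of intensity $\nu$ in the exchange couplings. Perturbative calculations have led to competing predictions for its spin transport. We prove that transport is diffusive for every $\nu>0$, with diffusion constant exactly $D=\nu+\nu^{-1}$. For weak noise, the diffusive law holds at wavelengths much larger than $\nu^{-2}$ and fails at much smaller ones. This fixes the crossover time $\nu^{-3}$.

We also obtain the full non-linear hydrodynamics. For all macroscopic times, the magnetisation converges to the solution of the Leggett equation
\[
\partial_t m=\partial_x j\,,\qquad \nu j-m\times j=\nu D\,\partial_x m\,.
\]
The same results hold, with $D=\nu^{-1}$, for the integrable discretisation of the Schr\"odinger map equation updated at random times. Finally, we show that the Leggett equation has global smooth solutions, and that for data of constant length they converge to solutions of the Schr\"odinger map equation as $\nu\to0$.
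\end{abstract}
\maketitle

\section{Introduction}
This paper is about the following question: \textit{which law governs the transport of spin in a lattice Schr\"odinger map equation, once a rotation invariant noise has destroyed its integrability?} The Schr\"odinger map equation (SME) is
\begin{equation}\label{eq:SME}
\partial_t u=\partial_x(u\times\partial_xu)\,,\qquad |u|=1\,.
\end{equation}
E.~Gussetti and M.~Hofmanov\'a \cite{GH} approach its statistical behaviour in the manner of S.~Kuksin \cite{Kuksin}: they add a noise of amplitude $\sqrt\nu$ and a matching damping, and let $\nu\to0$ (see also \cite{GS}). Their noise is a random magnetic field, which changes the total spin. We place the noise in the exchange interaction instead. The total spin is then conserved, and one can ask how it spreads through a large system. Without noise the spreading is superdiffusive \cite{LZP,KP,BGI}, so the limit $\nu\to0$ is singular.

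We consider spins $S_x$ on the ring $\Z_N=\Z/N\Z$ and write
\[
d_x:=S_{x+1}-S_x\,,\qquad w_x:=S_x\times S_{x+1}\,,\qquad \bar S_x:=\tfrac12(S_x+S_{x+1})\,.
\]
Two models are treated together. Each has a generator $\cL=\sum_x\cL_x$ and an associated constant $D$.

\smallskip
\noindent\textbf{(Q) The quantum chain.} Here $S_x$ is the vector of Pauli matrices at the site $x$ of $(\mathbb C^2)^{\otimes N}$, and $P_x=\frac12(1+S_x\cdot S_{x+1})$ swaps the sites $x$ and $x+1$. The wave function solves
\[
\mathrm d\psi=\mathrm i\sum_xP_x\psi\,(\mathrm dt+\sqrt\nu\circ\mathrm dW^x_t)
\]
with independent Brownian motions $W^x$. Averaged observables evolve according to
\begin{equation}\label{eq:Q}
\cL_xF=-\mathrm i[P_x,F]+\nu(R_xF-F)\,,\qquad R_xF:=P_xFP_x\,,\qquad D:=\nu+\nu^{-1}\,.
\end{equation}
For $\nu=0$ this is the lattice SME $\dot S_x=S_x\times(S_{x-1}+S_{x+1})$. The model was introduced by J.~De~Nardis, S.~Gopalakrishnan, R.~Vasseur, B.~Ware \cite{DGVW}.

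\smallskip
\noindent\textbf{(C) The classical chain.} Here $S_x\in\mathbb S^2$. At the times of independent Poisson processes of rate $\nu^{-1}$, one for each bond, we perform the update
\begin{equation}\label{eq:gate}
(S_x,S_{x+1})\mapsto(S_x+\nu j_x,\,S_{x+1}-\nu j_x)\,,\qquad j_x=\frac{w_x+\nu d_x}{\nu^2+|\bar S_x|^2}\,.
\end{equation}
If $R_xF$ is the composition of $F$ with this map, then
\begin{equation}\label{eq:C}
\cL_xF=\nu^{-1}(R_xF-F)\,,\qquad D:=\nu^{-1}\,.
\end{equation}
Applied to even and odd bonds in turn, \eqref{eq:gate} is the integrable discretisation of the SME of \v Z.~Krajnik and T.~Prosen \cite{KP}, with time step $\nu$. The noise consists in the random order of the updates. The formal limit $\nu\to0$ is the chain of Y.~Ishimori \cite{Ishimori}.

\subsection{The first main result: the diffusion constant and the onset of diffusion}
Let $\tr$ be the normalised trace in (Q) and the uniform probability measure in (C). This is the stationary state at infinite temperature. We denote the scalar product of $L^2(\tr)$ by $\langle\cdot,\cdot\rangle$. For $k\in\frac{2\pi}N\Z$, set
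\[
M:=\sum_xe^{\mathrm ikx}S_x\,,\qquad \mathcal C_k(t):=\frac{\langle M,e^{t\cL}M\rangle}{\langle M,M\rangle}\,,\qquad \hat k:=2|\sin(k/2)|\,.
\]

\begin{theorem}\label{th:diffusion}
There are absolute constants $C,c>0$ such that the following holds for all $\nu>0$ and all $N$.
\begin{itemize}
\item[a.] In both models, if $0<|k|\le1$, then
\[
\sup_{t\ge0}\big|\mathcal C_k(t)-e^{-D\hat k^2t}\big|\le C\,\frac{\sqrt{|k|}}{\nu}\,.
\]
\item[b.] In both models, if $C\nu^2\le|k|\le c$, then
\[
\sup_{t\ge0}\big(\re\mathcal C_k(t)-e^{-D\hat k^2t}\big)\ge c\,.
\]
\item[c.] In model \textup{(Q)}, let $J:=\sum_xw_x$ and let $D(\lambda):=\nu+\frac1{3N}\langle J,(\lambda-\cL)^{-1}J\rangle$ be the Green--Kubo coefficient at the time scale $1/\lambda$. If $0<\lambda\le D$ and $N\ge8\sqrt{D/\lambda}$, then
\[
|D(\lambda)-D|\le CD\,(\lambda/\nu^3)^{1/4}\,.
\]
\end{itemize}
\end{theorem}

Thus the diffusion constant equals $D$ at every noise strength. By a.\ and b., the diffusive law sets in at the wavelength $\nu^{-2}$ and not earlier. The corresponding time is $(Dk^2)^{-1}\approx\nu^{-3}$.

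\subsection{The second main result: the hydrodynamic limit}
On $\T=\R/\Z$, consider the system
\begin{equation}\label{eq:L}
\partial_tm=\partial_xj\,,\qquad \nu j-m\times j=\nu D\,\partial_xm\,.
\end{equation}
After solving for $j$, it reads
\[
\partial_tm=D\,\partial_x\left[\frac{\nu^2\partial_xm+\nu\,m\times\partial_xm+(m\cdot\partial_xm)\,m}{\nu^2+|m|^2}\right].
\]
A.~J.~Leggett \cite{Leggett} obtained this equation for spin diffusion in liquid $^3$He from kinetic theory. In our chains it is exact.

A \textit{state} is a density $\rho\ge0$ with $\tr\rho=1$, and we write $\rho(F):=\tr(\rho F)$. We say that states $\rho^N$ \textit{have the profile} $m$ if, for all $\phi\in C^\infty(\T;\R^3)$,
\[
\lim_{N\to\infty}\rho^N\bigg(\Big(\frac1N\sum_x\phi(x/N)\cdot S_x-\int_\T\phi\cdot m\Big)^2\bigg)=0\,.
\]

\begin{theorem}\label{th:hydro}
Fix $\nu>0$ and $m_0\in C^\infty(\T;\R^3)$ with $|m_0|\le1$. In either model, let $\rho_0^N$ be states with the profile $m_0$ and with $\tr(\rho_0^N\log\rho_0^N)=O(N)$. Then, for every $t\ge0$, the states $\rho_t^N:=e^{tN^2\cL^*}\rho_0^N$ have the profile $m_t$, where $m$ is the smooth solution to \eqref{eq:L} with datum $m_0$.
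\end{theorem}

The entropy assumption always holds in (Q). No local equilibrium is assumed, and $m_0$ need not be small.

\subsection{The third main result: global solutions and the limit to the SME}
The next theorem provides the solution used above and removes the noise.

\begin{theorem}\label{th:pde}
Let $m_0\in C^\infty(\T;\R^3)$ with $|m_0|\le1$.
\begin{itemize}
\item[a.] For every $\nu>0$, equation \eqref{eq:L} has a unique solution $m^\nu\in C^\infty([0,\infty)\times\T)$ with datum $m_0$, and $|m^\nu|\le1$.
\item[b.] Let $m_0=\varrho u_0$ with $|u_0|=1$ and a constant $\varrho\in(0,1]$. Let $u$ be the smooth solution to \eqref{eq:SME} with datum $u_0$. Then $m^\nu(t,x)\to\varrho\,u(t/\varrho,x)$ locally uniformly as $\nu\to0$.
\end{itemize}
\end{theorem}

\begin{remark}
The exact constants depend on the dimension being one and on the nearest neighbour form of the noise. Energy is not conserved in either model. The SME is reached by taking first $N\to\infty$ and then $\nu\to0$. Theorem \ref{th:diffusion} b.\ shows that the diffusive law fails below the crossover, but it does not identify the law that replaces it.
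\end{remark}

Neither chain is of gradient type, and for such systems the transport coefficients are usually known only through a variational formula. The reason for the explicit answer is geometric. Regard the spins as the edges of a polygon, whose vector area is proportional to $\sum_{x<y}S_x\times S_y$. By Lemma \ref{lem:identity}, the spin current is $D$ times a gradient plus a multiple of the rate of change of this area. The area is not a local function, but it can be localised. In equilibrium the localisation produces a small error. Out of equilibrium it produces exactly the term $m\times j$ in \eqref{eq:L}.

\subsection{Literature on spin transport in noisy chains}
For superdiffusion in the integrable chains we refer to M.~Ljubotina, M.~\v Znidari\v c, T.~Prosen \cite{LZP}, to \cite{KP}, to the review \cite{BGI} and to the recent preprint \cite{XXZ}.

For model (Q), low order perturbation theory in the noise gave a logarithmically divergent diffusion coefficient in \cite{DGVW}. The authors expected diffusion to be restored eventually and left the time scale of the crossover open. The effective field theory of P.~Glorioso et al.\ \cite{Glorioso} predicts ordinary diffusion. The closest work to ours is that of P.~W.~Claeys, A.~Lamacraft, J.~Herzog-Arbeitman \cite{CLH}. They expanded around strong noise, kept only the sectors with one and two spin operators, and found $\nu+\nu^{-1}$ to that order. Theorem \ref{th:diffusion} shows that this value receives no corrections, even for arbitrarily weak noise. Z.-L.~Zhou and J.~Noronha \cite{ZN} compute a leading strong noise correction in a related XXZ model.

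The crossover has been studied numerically in other perturbed classical chains \cite{MGV,MM}. C.~McCarthy, S.~Gopalakrishnan, R.~Vasseur \cite{MGV} report a crossover time close to $g^{-6}$ for perturbations of amplitude $g$. This agrees with our $\nu^{-3}$ for $g=\sqrt\nu$. We know of no earlier derivation of the Leggett equation from a spin chain.

Several of our tools are classical. The area is the level one Yangian generator of the Heisenberg chain, see D.~Bernard \cite{Bernard}. The equilibrium estimates use the method of C.~Kipnis, S.~R.~S.~Varadhan \cite{KV} and resolvent test functions as in \cite{LQSY}. Entropy production is used as in M.~Z.~Guo, G.~C.~Papanicolaou, S.~R.~S.~Varadhan \cite{GPV}. In place of the block estimates and the spectral gap of the non-gradient method \cite[Chapter 7]{KL}, we use a microscopic version of the div-curl argument of F.~Murat and L.~Tartar \cite{Murat}. The limit first appears as a statistical solution in the sense of C.~Foia\c s \cite{Foias}.

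\subsection{Organization of the paper}
Section \ref{sec:notation} fixes the notation. Section \ref{sec:chain} contains the identity for the current and the basic estimates. Theorems \ref{th:diffusion}, \ref{th:hydro} and \ref{th:pde} are proved in Sections \ref{sec:diffusion}, \ref{sec:hydro} and \ref{sec:pde} respectively. Section \ref{sec:pde} does not depend on the earlier ones. Appendix \ref{sec:app} contains a regularity lemma.

\section{Notations and setting.}\label{sec:notation}
An \textit{observable} is a matrix in (Q) and a bounded measurable function in (C), or a vector of three of these. The generators act componentwise. We write $\|\cdot\|_\infty$ for the operator or supremum norm, and
\[
\langle F,G\rangle:=\tr(F^*\cdot G)\,,\qquad \|F\|^2:=\langle F,F\rangle\,,\qquad \cE(F):=-\re\langle F,\cL F\rangle\,.
\]
We have $\tr S_x=0$ and $\tr(S_x^aS_y^b)=\chi\delta_{ab}\delta_{xy}$, with $\chi=1$ in (Q) and $\chi=\frac13$ in (C). The trace of a product of spin components vanishes if some site occurs exactly once. Counting the remaining products gives
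\begin{equation}\label{eq:count}
\|F\|\le C_p\,\ell^{p/2}
\end{equation}
for every polynomial $F$ of degree $p$ in the spins of $\ell$ sites whose coefficients are bounded by $1$.

In (C) we have $\bar S_x\cdot d_x=0$ and $w_x=\bar S_x\times d_x$. The map \eqref{eq:gate} fixes $\bar S_x$ and sends $d_x$ to
\[
\frac{(|\bar S_x|^2-\nu^2)\,d_x-2\nu\,\bar S_x\times d_x}{|\bar S_x|^2+\nu^2}\,.
\]
It therefore rotates the pair of spins about $\bar S_x$ by an angle that depends only on $|\bar S_x|$, and it preserves the uniform measure. Hence, in both models, $R_x$ is a trace preserving automorphism of the algebra of observables.

We call $G$ \textit{$x$-invariant} if $R_xG=G$. Polynomials in $\bar S_x$ and in the spins $S_y$, $y\ne x,x+1$, are $x$-invariant. For $x$-invariant $G,G'$,
\begin{equation}\label{eq:module}
\cL_xG=0\,,\qquad \cL_x(GYG')=G(\cL_xY)G'\,.
\end{equation}
We write $F\equiv_xY$ if $F-Y$ is $x$-invariant. If $F\equiv_xY_x$ for every $x$, then $\cL F=\sum_x\cL_xY_x$.

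The \textit{current} is $j_x:=\cL_xS_x$, in agreement with \eqref{eq:gate}. Since $\bar S_x$ is $x$-invariant,
\begin{equation}\label{eq:current}
\cL S_x=j_x-j_{x-1}\,,\qquad \cL_xd_x=-2j_x\,.
\end{equation}

\section{Some results on the noisy chains}\label{sec:chain}
\subsection{The current and the area}
\begin{lemma}\label{lem:identity}
In both models,
\begin{equation}\label{eq:identity}
j_x=D\,d_x-\frac1{2\nu}\cL_xw_x\,.
\end{equation}
\end{lemma}
\begin{proof}
In (Q), set $KF:=-\mathrm i[P_x,F]$. The commutation relations of the Pauli matrices give $KS_x=w_x$. From $P_x^2=1$ we get $K^2=2(R_x-1)$, hence $Kw_x=2d_x$. Moreover $R_xw_x=-w_x$. Thus $j_x=w_x+\nu d_x$ and $\cL_xw_x=2d_x-2\nu w_x$, which gives \eqref{eq:identity}.

In (C), formula \eqref{eq:gate} and $\bar S_x\times w_x=-|\bar S_x|^2d_x$ give $\nu j_x-\bar S_x\times j_x=d_x$. It remains to note that $\cL_xw_x=\bar S_x\times\cL_xd_x=-2\bar S_x\times j_x$.
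\end{proof}

For an antisymmetric kernel $f$ on $\Z_N\times\Z_N$, define the weighted area
\[
A_f:=\frac12\sum_{x\ne y}f_{x,y}\,S_x\times S_y\,.
\]
Inserting $S_x=\bar S_x-\frac12d_x$ and $S_{x+1}=\bar S_x+\frac12d_x$, we find
\begin{equation}\label{eq:area}
A_f\equiv_xf_{x,x+1}\,w_x+\frac12\,d_x\times\sum_{y\ne x,x+1}(f_{x+1,y}-f_{x,y})S_y\,.
\end{equation}

\begin{lemma}\label{lem:area}
Let $1\le\ell\le N/4$ be an integer and let $\phi:\Z_N\to\mathbb C$ satisfy $|\phi_x|\le b$ and $|\phi_{x+1}-\phi_x|\le b/\ell$. Set
\[
A:=\sum_x\sum_{r=1}^\ell\frac{\ell+1-r}{\ell}\,\phi_x\,S_x\times S_{x+r}\,.
\]
Then $\|A\|^2\le CNb^2\ell$, and there are $Y_x$ with $\|Y_x\|^2\le Cb^2/\ell$ such that
\[
\cL A=\sum_x\phi_x\cL_xw_x+\sum_x\cL_xY_x\,.
\]
\end{lemma}
\begin{proof}
The terms of $A$ are orthogonal, which gives the first bound. We have $A=A_f$ with $f_{x,x+1}=\phi_x$. Let $Y_x$ be the last term in \eqref{eq:area}. The sum in it has at most $2\ell$ non-zero terms. They are orthogonal and their coefficients are bounded by $2b/\ell$.
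\end{proof}

\subsection{A bound in equilibrium}
\begin{lemma}\label{lem:KV}
For all observables $F$ and $Y_x$,
\[
\Big|\Big\langle F,\sum_x\cL_xY_x\Big\rangle\Big|^2\le2D\,\cE(F)\sum_x\|Y_x\|^2\,.
\]
\end{lemma}
\begin{proof}
The operator $1+\cL_x/D$ is unitary on $L^2(\tr)$. In (C) it equals $R_x$. In (Q), split a matrix into four blocks along the eigenspaces of $P_x$. The blocks are orthogonal, $\cL_x$ acts on them as multiplication by $0$ or by $-2\nu\pm2\mathrm i$, and $|D-2\nu\pm2\mathrm i|=D$. Unitarity gives $\|\cL_x^*F\|^2=-2D\re\langle F,\cL_xF\rangle$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Bounds out of equilibrium}
In this subsection $\rho_t=\rho^N_t$ is as in Theorem \ref{th:hydro}. Constants may depend on $\nu$ and on the entropy bound.

\begin{lemma}\label{lem:entropy}
Let $0\le s\le t$. For all observables $Y_x$,
\begin{equation}\label{eq:supbound}
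\int_s^t\sum_x|\rho_r(\cL_xY_x)|\dd r\le C\sqrt{t-s}\,\max_x\|Y_x\|_\infty\,.
\end{equation}
Let $G_x$ be $x$-invariant vector observables, possibly time dependent. Assume $\|[g,G_x]\|_\infty\le\varepsilon\|g\|_\infty$ for all scalar observables $g$ of the sites $x,x+1$. Then
\begin{equation}\label{eq:L2bound}
\Big(\int_s^t\sum_x|\rho_r(j_x\cdot G_x)|\dd r\Big)^2\le\frac CN\int_s^t\sum_x\big[\rho_r(G_x^*\cdot G_x+G_x\cdot G_x^*)+\varepsilon^2\big]\dd r\,.
\end{equation}
\end{lemma}
\begin{proof}
Set $\sigma_x:=R_x^{-1}\rho$ and $h_x:=\sqrt{\sigma_x}-\sqrt\rho$. Let $\gamma=\nu$ in (Q) and $\gamma=\nu^{-1}$ in (C). By mixing $\rho_0$ with $1$ and passing to the limit, we may assume that $\rho$ is bounded below. The commutator in \eqref{eq:Q} does not change the entropy, and $\sigma_x$ has the same entropy as $\rho$. Hence
\[
\frac{\mathrm d}{\mathrm dt}\tr(\rho\log\rho)=-\gamma N^2\sum_x\tr\big(\sigma_x(\log\sigma_x-\log\rho)\big)\le-\gamma N^2\sum_x\|h_x\|^2\,.
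\]
Here we used $a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$. In (Q), this is applied to pairs of eigenvalues of $\sigma_x$ and $\rho$, weighted by the squared overlaps of the eigenvectors. Since the entropy is non-negative,
\begin{equation}\label{eq:production}
\int_0^\infty\sum_x\|h_x\|^2\dd t\le C/N\,.
\end{equation}

For any $Y$ we can write $\cL_xY=(R_x-1)g$ with $\|g\|_\infty\le C\|Y\|_\infty$. Take $g=Y/\nu$ in (C). In (Q) take $g=-\frac12\cL_xY$, since $R_x\cL_x=-\cL_x$. If $G$ is $x$-invariant, then $\rho((\cL_xY)G)=\tr((\sigma_x-\rho)gG)$. From $\sigma_x-\rho=h_x\sqrt{\sigma_x}+\sqrt\rho\,h_x$ and $\sigma_x(GG^*)=\rho(GG^*)$ we obtain
\begin{align*}
|\rho((\cL_xY)G)|&\le\|h_x\|\big(\|\sqrt{\sigma_x}\,gG\|+\|gG\sqrt\rho\|\big)\\
&\le\|h_x\|\Big(\|g\|_\infty\big[\rho(GG^*)^{1/2}+\rho(G^*G)^{1/2}\big]+\|[g,G]\|_\infty\Big)\,.
\end{align*}
Choose $G=1$ for \eqref{eq:supbound}. For \eqref{eq:L2bound}, let $Y$ and $G$ be the components of $S_x$ and $G_x$. In both cases, conclude by \eqref{eq:production} and the Cauchy--Schwarz inequality.
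\end{proof}

\section{Proof of Theorem \ref{th:diffusion}}\label{sec:diffusion}
All constants in this section are absolute. In the first two subsections we set $\lambda:=D\hat k^2$ and $\phi_x:=e^{\mathrm ik(x+1)}-e^{\mathrm ikx}$. Then
\[
|\phi_x|=\hat k\,,\qquad \|M\|^2=3\chi N\,,\qquad M\equiv_x\tfrac12\phi_xd_x\,,\qquad \sum_x\phi_xd_x=\hat k^2M\,.
\]

\subsection{Proof of Theorem \ref{th:diffusion} a}
By \eqref{eq:current} and \eqref{eq:identity},
\[
\cL M=-\sum_x\phi_xj_x=-\lambda M+\frac1{2\nu}\sum_x\phi_x\cL_xw_x\,.
\]
Apply Lemma \ref{lem:area} with $b=|k|$ and $\ell=\lfloor1/|k|\rfloor\le N/2\pi$. We get
\[
\cL\Big(M-\frac A{2\nu}\Big)=-\lambda M-\frac1{2\nu}\sum_x\cL_xY_x\,,\qquad \|A\|^2\le CN|k|\,,\qquad \sum_x\|Y_x\|^2\le CN|k|^3\,.
\]
The function $F_t:=e^{t\cL^*}M$ satisfies $\|F_t\|^2+2\int_0^t\cE(F_s)\dd s=\|M\|^2$. For $z(t):=\langle F_t,M-A/2\nu\rangle$, Lemma \ref{lem:KV} gives
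\[
|z'+\lambda z|\le\frac\lambda{2\nu}\|M\|\|A\|+\frac C\nu\big(DN|k|^3\,\cE(F_t)\big)^{1/2}\,.
\]
By Duhamel's formula and the Cauchy--Schwarz inequality in time,
\[
|z(t)-e^{-\lambda t}z(0)|\le\frac C\nu\|M\|\Big(\|A\|+\sqrt{DN|k|^3/\lambda}\Big)\le C\frac{\sqrt{|k|}}\nu\|M\|^2\,.
\]
The same bound holds for $|z(t)-\|M\|^2\mathcal C_k(t)|\le\|M\|\|A\|/2\nu$, and the claim follows.

\subsection{Proof of Theorem \ref{th:diffusion} b}
It suffices to prove that
\[
\varkappa:=\re\int_0^\infty\lambda e^{-\lambda t}\mathcal C_k(t)\dd t\ge\frac12+c\,,
\]
because the same average of $e^{-\lambda t}$ equals $\frac12$.

\smallskip
\noindent\textit{Step 1: a variational inequality.} Let $F:=\lambda(\lambda-\cL^*)^{-1}M$. Then
\[
\varkappa\|M\|^2=\re\langle F,M\rangle=\|F\|^2+\cE(F)/\lambda\,.
\]
Suppose that $\cL\Psi=\sum_x\cL_xY_x+Z$. Since $\langle M,\Psi\rangle=\langle F,\Psi-\cL\Psi/\lambda\rangle$, Lemma \ref{lem:KV} gives
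\begin{equation}\label{eq:variational}
|\langle M,\Psi\rangle|^2\le\varkappa\|M\|^2\Big(\|\Psi-Z/\lambda\|^2+\frac2{\hat k^2}\sum_x\|Y_x\|^2\Big)\,.
\end{equation}
For $\Psi=M$, $Y_x=\frac12\phi_xd_x$ and $Z=0$, both terms in the bracket equal $\|M\|^2$, because $\|d_x\|^2=6\chi$. This yields $\varkappa\ge\frac12$. We improve the bound by adding a cubic term to $M$.

\smallskip
\noindent\textit{Step 2: the cubic term.} Let $\delta>0$ be a small absolute constant, to be chosen last. Assume $\delta^{-3}\nu^2\le|k|\le\delta^2$ and set $\ell:=\lceil\delta/|k|\rceil$. Then $\ell\le\delta N$ and
\begin{equation}\label{eq:small}
\ell^{-1}+|k|\ell+\nu\sqrt\ell+\frac{\nu}{|k|\sqrt\ell}\le C\delta\,.
\end{equation}
Label the sites near $0$ by integers. Set $\psi_x:=(1-|x|/\ell)_+$ and
\[
n:=\sum_x\psi_xS_x\,,\qquad a:=\sum_{x<y}\psi_x\psi_y\,S_x\times S_y\,,\qquad \Xi^0:=n\times a\,.
\]
For each bond define
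\[
p_x:=\tfrac12(\psi_{x+1}-\psi_x)d_x\,,\qquad n^x:=n-p_x\,,\qquad b_x:=\sum_{y>x+1}\psi_yS_y-\sum_{y<x}\psi_yS_y\,.
\]
The observable $n^x$ is $x$-invariant, and \eqref{eq:area} gives $a\equiv_x\psi_x\psi_{x+1}w_x+p_x\times b_x$. Therefore
\[
\Xi^0\equiv_xp_x\times a+n^x\times(p_x\times b_x)+\psi_x\psi_{x+1}\,n^x\times w_x\,.
\]
By \eqref{eq:identity} and \eqref{eq:current}, $\cL_xw_x=2\nu Dd_x+\nu\cL_xd_x$. Together with \eqref{eq:module}, this gives $\cL\Xi^0=\sum_x\cL_xY^0_x+Z^0$, where
\begin{align*}
Y_x^0&:=p_x\times a+n^x\times(p_x\times b_x)+\nu\psi_x\psi_{x+1}\,n^x\times d_x\,,\\
Z^0&:=2\nu D\Big(n\times\sum_x\psi_x\psi_{x+1}d_x-\sum_x\psi_x\psi_{x+1}\,p_x\times d_x\Big)\,.
\end{align*}
At most $2\ell$ of the $Y^0_x$ are non-zero. We have $\|p_x\|_\infty\le C/\ell$. After a summation by parts, $\sum_x\psi_x\psi_{x+1}d_x$ is linear in the spins with coefficients $O(1/\ell)$. Hence \eqref{eq:count} and \eqref{eq:small} give
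\begin{equation}\label{eq:sizes}
\|\Xi^0\|\le C\ell^{3/2}\,,\qquad \|Y^0_x\|\le C\,,\qquad \|Z^0\|\le C\nu D\,.
\end{equation}

We compute $\langle d_x,Y_x^0\rangle$ by first taking the trace over the sites $y\ne x,x+1$. The first term of $Y_x^0$ contributes $O(1/\ell)$ and the third contributes $O(\nu)$. The trace of $S_y\times(d_x\times S_y)$ over the site $y$ is $2\chi d_x$. So the second term contributes
\[
6\chi^2(\psi_{x+1}-\psi_x)\Big(\sum_{y>x+1}\psi_y^2-\sum_{y<x}\psi_y^2\Big)\,.
\]
Summing by parts, we obtain
\begin{equation}\label{eq:gain}
\sum_x\langle d_x,Y_x^0\rangle=6\chi^2\sum_x\psi_x(\psi_{x-1}^2+\psi_{x+1}^2)+O(1+\nu\ell)=\ell\big(6\chi^2+O(\delta)\big)\,.
\end{equation}

\smallskip
\noindent\textit{Step 3: conclusion.} Let $\theta_y$ be the translation by $y$ and set
\[
(\Xi,\,Z',\,Y'_x):=\frac{|k|}\ell\sum_ye^{\mathrm iky}\,\theta_y(\Xi^0,\,Z^0,\,Y^0_{x-y})\,.
\]
Then $\cL\Xi=\sum_x\cL_xY_x'+Z'$. By rotation invariance, $\Xi^0$ and $Z^0$ have trace zero. Their translates at distance larger than $2\ell$ are therefore orthogonal. From \eqref{eq:sizes} and \eqref{eq:small},
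\[
\|\Xi\|^2\le CN(k\ell)^2\le CN\delta^2\,,\qquad \|Z'/\lambda\|^2\le\frac{CN\nu^2}{k^2\ell}\le CN\delta^2\,,\qquad \|Y_x'\|\le C|k|\,.
\]
Since $e^{-\mathrm ikv}=1+O(\delta)$ for $|v|\le\ell$, equation \eqref{eq:gain} gives
\[
\langle d_x,Y_x'\rangle=\frac{|k|}\ell e^{\mathrm ikx}\sum_ve^{-\mathrm ikv}\langle d_v,Y_v^0\rangle=|k|e^{\mathrm ikx}\big(6\chi^2+O(\delta)\big)\,.
\]
Thus $|\sum_x\langle\phi_xd_x,Y_x'\rangle|\ge cNk^2$ for small $\delta$.

Apply \eqref{eq:variational} with $\Psi=M+z\Xi$, $Y_x=\frac12\phi_xd_x+zY_x'$ and $Z=zZ'$, where $|z|\le1$. Choose the phase of $z$ so that $z\sum_x\langle\phi_xd_x,Y_x'\rangle$ is negative. We obtain
\[
\varkappa\ge\frac{1-C\delta}{2-c|z|+C|z|^2+C\delta}\,,
\]
with $c$ and $C$ independent of $\delta$ and $z$. Fix first $|z|$ and then $\delta$ small enough. The right hand side is then an absolute constant larger than $\frac12$.

\subsection{Proof of Theorem \ref{th:diffusion} c}
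In (Q) we have $J=\sum_xj_x=-\frac12\sum_x\cL_xd_x$. Let $F:=(\lambda-\cL^*)^{-1}J$. By Lemma \ref{lem:KV},
\[
\lambda\|F\|^2+\cE(F)=\re\langle F,J\rangle\le\sqrt{3ND\,\cE(F)}\,,
\]
so the left hand side is at most $3ND$. Apply Lemma \ref{lem:area} with $\phi=1$ and $\ell=\lceil\sqrt{D/\lambda}\,\rceil$. By \eqref{eq:identity}, $2\nu J=-\cL A+\sum_x\cL_xY_x$. Hence
\[
2\nu\langle F,J\rangle=\langle J,A\rangle-\lambda\langle F,A\rangle+\Big\langle F,\sum_x\cL_xY_x\Big\rangle\,.
\]
The first term equals $\sum_x\|w_x\|^2=6N$. The other two are bounded by
\[
CN\sqrt D\,\big(\sqrt{\lambda\ell}+\sqrt{D/\ell}\,\big)\le CND^{3/4}\lambda^{1/4}\,.
\]
Therefore $|D(\lambda)-\nu-\nu^{-1}|\le C\nu^{-1}D^{3/4}\lambda^{1/4}$. This implies the claim because $D\ge\nu^{-1}$.

\section{Proof of Theorem \ref{th:hydro}}\label{sec:hydro}
Fix $T>0$ and denote by $(\bar m,\bar\jmath)$ the solution given by Theorem \ref{th:pde} a. All limits $N\to\infty$ are taken along a free ultrafilter. The limit that we find does not depend on the ultrafilter, so the whole sequence converges. Error terms refer to the norm $\|\cdot\|_\infty$ and are uniform in $x$.

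\subsection{The limit is a family of measures}
Let $\cM$ be the unit ball of $L^\infty(\T;\R^3)$ with the weak-$*$ topology, and write $(m,\phi):=\int_\T m\cdot\phi$. A \textit{polynomial} on $\cM$ is a real polynomial $\Phi$ in finitely many functions $(m,\phi)$ with smooth $\phi$. We denote its $L^2(\T)$-gradient by $\Phi'(m)\in C^\infty(\T;\R^3)$.

Let $\Phi^N$ be the observable obtained by substituting $N^{-1}\sum_y\phi(y/N)\cdot S_y$ for $(m,\phi)$. Two such sums commute up to $O(1/N)$, so the order of the factors matters only up to $O(1/N)$. Let $\Phi^{N,x}$ be obtained from $\Phi^N$ by replacing both $S_x$ and $S_{x+1}$ by $\bar S_x$. It is $x$-invariant. The replacement subtracts $\frac1{2N}(\phi(\frac{x+1}N)-\phi(\frac xN))\cdot d_x$ from each factor. Hence
\begin{equation}\label{eq:expand}
N^2(\Phi^N-\Phi^{N,x})=\tfrac12\,d_x\cdot\big[\partial_x\Phi'(x/N)\big]^{N,x}+O(1/N)\,.
\end{equation}
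By \eqref{eq:supbound}, the functions $t\mapsto\rho_t(\Phi^N)$ are uniformly H\"older continuous. They converge uniformly on $[0,T]$ to a limit $\pi_t(\Phi)$.

The functional $\pi_t$ is real and linear, and $\pi_t(1)=1$. For all $\Phi$ and $\phi$ it satisfies
\[
\pi_t(\Phi^2)\ge0\,,\qquad \big|\pi_t\big((m,\phi)\,\Phi^2\big)\big|\le\|\phi\|_{L^1}\,\pi_t(\Phi^2)\,.
\]
In the Hilbert space with scalar product $\pi_t(\Phi_1\Phi_2)$, the multiplications by $(m,\phi)$ are thus commuting self-adjoint operators of norm at most $\|\phi\|_{L^1}$. By the spectral theorem, $\pi_t$ is a probability measure on $\cM$. By assumption $\pi_0=\delta_{m_0}$, and we must show that $\pi_t=\delta_{\bar m_t}$.

\subsection{The limit current}
Let $\mathcal H:=L^2\big(\mathrm dt\,\pi_t(\mathrm dm);L^2(\T;\R^3)\big)$. A \textit{test field} $G$ is a finite sum of products $\zeta(t)\phi(x)\Phi(m)$, where $\zeta$ is bounded and measurable, $\phi$ is smooth and $\Phi$ is a polynomial. Test fields are dense in $\mathcal H$. We apply \eqref{eq:L2bound} to $G_x=G(t,x/N)^{N,x}$, with $\varepsilon=O(1/N)$. Its right hand side converges to a constant multiple of $\|G\|_{\mathcal H}^2$. By the Riesz representation theorem, there is $\bj\in\mathcal H$ such that
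\begin{equation}\label{eq:limitcurrent}
\lim_N\ \re\int_0^T\sum_x\rho_t\big(j_x\cdot G(t,x/N)^{N,x}\big)\dd t=\int_0^T\!\!\int_\cM(\bj,G)\dd\pi_t\dd t
\end{equation}
for all test fields.

Now apply $\cL_x$ to \eqref{eq:expand} and sum over $x$. The error term is negligible by \eqref{eq:supbound}. Using \eqref{eq:module}, \eqref{eq:current} and \eqref{eq:limitcurrent}, we obtain
\begin{equation}\label{eq:liouville}
\pi_t(\Phi)-\pi_0(\Phi)=-\int_0^t\!\!\int_\cM\big(\bj,\partial_x\Phi'(m)\big)\dd\pi_s\dd s\,.
\end{equation}

\subsection{Identification of the current}
\begin{lemma}\label{lem:constitutive}
For $\mathrm dt\,\pi_t(\mathrm dm)$-almost every $(t,m)$, we have $m\in H^1(\T)$ and
\[
\nu\,\bj-m\times\bj=\nu D\,\partial_xm\,.
\]
\end{lemma}
\begin{proof}
Fix $\phi\in C^\infty(\T;\R)$, $\zeta\in C_c^\infty(0,T)$ and a polynomial $\Phi$. Let $\eta_n$ be the Fej\'er kernel, and set $K_n(z):=1-2\int_0^z\eta_n$ for $0<z<1$. This is an odd function on $\T$, smooth away from $0$, with $K_n(0^+)=1$. Moreover
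\[
\omega_n:=\|K_n\|_{L^1}+\int_\T\operatorname{dist}(z,0)\,\eta_n(z)\dd z\longrightarrow0\qquad\text{as }n\to\infty\,.
\]
Define
\[
f(\xi,\xi'):=\tfrac12\big(\phi(\xi)+\phi(\xi')\big)K_n(\xi'-\xi)\,,\qquad f_{x,y}:=f(x/N,y/N)\,.
\]
Away from the diagonal,
\[
\partial_\xi f=\big(\phi(\xi)+\phi(\xi')\big)\eta_n(\xi'-\xi)+\tfrac12\phi'(\xi)K_n(\xi'-\xi)\,.
\]
This differs from $2\phi(\xi)\eta_n(\xi'-\xi)$ by $O(\omega_n)$ in $L^1(\mathrm d\xi')$.

Below, $\mathcal R$ denotes any term of norm at most $C\omega_n+C_n/N$, with $C$ independent of $n$. We have $N^{-2}A_f=\mathcal R$ and $f_{x,x+1}=\phi(x/N)+\mathcal R$. Since $\eta_n$ is a trigonometric polynomial, $\eta_n*m$ is a test field. Set $\mu_x:=[\eta_n*m(x/N)]^{N,x}$. By \eqref{eq:expand} and \eqref{eq:area},
\[
A_f\Phi^N=A_f\Phi^{N,x}+\mathcal R\equiv_x\phi(x/N)\,(w_x+d_x\times\mu_x)\,\Phi^{N,x}+\mathcal R\,.
\]
Apply $\cL_x$ and use \eqref{eq:identity}. This gives
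\[
\cL(A_f\Phi^N)=2\sum_x\phi(x/N)\big(\nu Dd_x-\nu j_x-j_x\times\mu_x\big)\Phi^{N,x}+\sum_x\cL_x\mathcal R\,.
\]
We evaluate this identity in $\rho_t$, integrate against $\zeta$ and take real parts. The left hand side gives $-N^{-2}\re\int\zeta'\rho_t(A_f\Phi^N)\dd t$, which is of type $\mathcal R$. So is the contribution of the last sum, by \eqref{eq:supbound}. In the term containing $d_x$, we replace $\Phi^{N,x}$ by $\Phi^N$ at the cost $O(1/N)$ and sum by parts. The terms containing $j_x$ converge by \eqref{eq:limitcurrent}. The result is
\[
\bigg|\int_0^T\!\!\int_\cM\zeta\,\Phi\int_\T\Big[\nu D\,\phi'm+\phi\big(\nu\bj-(\eta_n*m)\times\bj\big)\Big]\dd x\dd\pi_t\dd t\bigg|\le C\omega_n\,.
\]
As $n\to\infty$, $\eta_n*m\to m$ in $\mathcal H$ by dominated convergence. Since $\zeta$ and $\Phi$ are arbitrary, the inner integral with $m$ in place of $\eta_n*m$ vanishes almost everywhere. It remains to let $\phi$ run through a countable dense subset of $C^1(\T)$.
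\end{proof}

\subsection{Uniqueness of the statistical solution}
Set $e:=m-\bar m_t$ and $q:=\bj-\bar\jmath_t$. By Lemma \ref{lem:constitutive} and \eqref{eq:L}, $\partial_xe\in\mathcal H$ and
\[
\nu D\,\partial_xe=\nu q-m\times q-e\times\bar\jmath\,.
\]
Taking the scalar product with $q$, we get
\[
-\nu D\,q\cdot\partial_xe\le-\nu|q|^2+|e||\bar\jmath||q|\le C|e|^2\,.
\]
Let $\Pi_n$ be the projection on the Fourier modes of order at most $n$. The function $\frac12\|\Pi_ne\|_{L^2}^2$ is a polynomial on $\cM$ whose coefficients are smooth in time. By \eqref{eq:liouville} and the product rule,
\[
\frac12\int_\cM\|\Pi_ne\|_{L^2}^2\dd\pi_t=-\int_0^t\!\!\int_\cM(q,\Pi_n\partial_xe)\dd\pi_s\dd s\,.
\]
Letting $n\to\infty$ gives $\int\|e\|_{L^2}^2\dd\pi_t\le C\int_0^t\int\|e\|^2_{L^2}\dd\pi_s\dd s$. By Gronwall's lemma, $\pi_t=\delta_{\bar m_t}$. This proves Theorem \ref{th:hydro}.

\section{Proof of Theorem \ref{th:pde}}\label{sec:pde}
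We rescale time so that $\nu D=1$. The factor is $1$ or $1+\nu^2$, so this does not affect either statement. In this section $\|\cdot\|_p$ is the norm of $L^p(\T)$. The equation becomes
\begin{equation}\label{eq:quasi}
\partial_tm=\partial_x\big(B(m)\partial_xm\big)\,,\qquad B(m):=(\nu-m\times\cdot\,)^{-1}\,.
\end{equation}
The matrix $B$ is smooth, and $\xi\cdot B(m)\xi=\nu|B(m)\xi|^2\ge\nu|\xi|^2/(\nu^2+|m|^2)$. The system is thus strongly parabolic. By the local theory \cite[Chapter 15]{Taylor}, it has a unique maximal smooth solution, which continues as long as all its Sobolev norms stay bounded.

From $\partial_xm=\nu j-m\times j$ we get $m\cdot\partial_xm=\nu\,m\cdot j$ and $j\cdot\partial_xm=\nu|j|^2$. Hence
\begin{equation}\label{eq:modulus}
\partial_t|m|^2=\nu^{-1}\partial_x^2|m|^2-2\nu|j|^2\,.
\end{equation}
In particular $|m|\le1$.

\subsection{Proof of Theorem \ref{th:pde} a}
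Suppose that the maximal time $T$ is finite. Regard $m$ as a periodic function on $\R$, and let $p_t$ be the kernel of $e^{t\partial_x^2}$. Duhamel's formula for \eqref{eq:modulus} and Fatou's lemma give, for every $x_0$,
\[
2\nu\int_0^T\!\!\int_\R p_{(T-t)/\nu}(x-x_0)\,|j(t,x)|^2\dd x\dd t\le1\,.
\]
Fix $\sigma\in(0,1)$. On the rectangle $|x-x_0|<R$, $\sigma R^2<T-t<R^2$, the kernel is at least $c_{\sigma,\nu}/R$. Since the double integral converges, the integral of $R^{-1}|j|^2$ over this rectangle tends to $0$ as $R\to0$. The same holds for $R^{-1}|\partial_xm|^2$.

Rescale the rectangle parabolically to unit size. Then $\partial_xm\to0$ in $L^2$ and $\partial_tm\to0$ in $L^2_tH_x^{-1}$. By Poincar\'e's inequality, the distance in $L^2$ from $m$ to the constants tends to $0$. Since $|m|\le1$ and $\sigma$ is arbitrary, we obtain $U(T,x_0;R)\to0$, in the notation of Appendix \ref{sec:app}. By Lemma \ref{lem:epsilon} and the compactness of $\T$, the solution is uniformly H\"older continuous on $[0,T)\times\T$.

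Given $\varepsilon>0$, mollification in space now gives a splitting $m=m^1+m^2$ with
\[
\|m^1\|_\infty\le\varepsilon\,,\qquad \|\partial_x^2m^1\|_2\le2\|\partial_x^2m\|_2\,,\qquad \|\partial_xm^2\|_\infty\le C_\varepsilon\,.
\]
An integration by parts gives $\|\partial_xm^1\|_4^4\le9\|m^1\|_\infty^2\|\partial_x^2m^1\|_2^2$. Testing \eqref{eq:quasi} with $-\partial_x^2m$, we find
\[
\frac{\mathrm d}{\mathrm dt}\|\partial_xm\|_2^2+c\|\partial_x^2m\|_2^2\le C\|\partial_xm\|_4^4\le C\varepsilon^2\|\partial_x^2m\|_2^2+C_\varepsilon\,.
\]
For small $\varepsilon$ this shows that $m\in L^2(0,T;H^2)$, and hence $\int_0^T\|\partial_xm\|_\infty^2\dd t<\infty$. For every integer $s\ge1$, the energy estimate and Moser's commutator inequality give
\[
\frac{\mathrm d}{\mathrm dt}\|m\|_{H^s}^2\le C_s\big(1+\|\partial_xm\|_\infty^2\big)\|m\|_{H^s}^2\,.
\]
All Sobolev norms stay bounded up to time $T$, which is a contradiction.

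\subsection{Proof of Theorem \ref{th:pde} b}
Fix $T>0$ and let $\nu\le1$. Constants may depend on $u_0$, $\varrho$ and $T$, but not on $\nu$. Write $m=sv$ with $s=|m|$, and set $\beta:=j\cdot v$. Consider the largest interval $[0,T_\nu]\subset[0,T]$ on which
\begin{equation}\label{eq:bootstrap}
s\ge\varrho/2\,,\qquad \|\beta\|_2\le1\,,\qquad \|\partial_xv\|_2\le\|\partial_xu_0\|_2+1\,.
\end{equation}
Solving for the current gives
\begin{equation}\label{eq:polar}
\nu\beta=\partial_xs\,,\qquad j=\beta v+\alpha_1\partial_xv+\alpha_2\,v\times\partial_xv\,,\qquad \alpha_1=\frac{\nu s}{\nu^2+s^2}\,,\quad \alpha_2=\frac{s^2}{\nu^2+s^2}\,.
\end{equation}
In particular $\beta=0$ at time $0$, and $\|j\|_2\le C$ on $[0,T_\nu]$.

The norm of $\partial_xe^{t\partial_x^2}$ from $L^1(\T)$ to $L^2(\T)$ is at most $Ct^{-3/4}e^{-t}$, which is integrable. Since $|m_0|$ is constant, Duhamel's formula for \eqref{eq:modulus} gives $\|\partial_x(s^2)\|_2\le C\nu^2$. Also $|\frac{\mathrm d}{\mathrm dt}\int_\T s^2|\le C\nu$. Therefore
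\begin{equation}\label{eq:improved}
\|\beta\|_2+\|s-\varrho\|_\infty\le C\nu\,.
\end{equation}

Let $\tau:=\partial_x^2v+|\partial_xv|^2v$. The part of $\partial_tm=\partial_xj$ orthogonal to $v$ reads
\[
s\,\partial_tv=\alpha_1\tau+\alpha_2\,v\times\tau+(\beta+\partial_x\alpha_1)\partial_xv+(\partial_x\alpha_2)\,v\times\partial_xv\,.
\]
Here $\alpha_1/s\ge\nu/2$ and $|\partial_x\alpha_i|\le C|\beta|$. From $\partial_x|\partial_xv|^2=2\tau\cdot\partial_xv$ we get $\|\partial_xv\|_\infty^2\le C(1+\|\tau\|_2)$. Hence
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|\partial_xv\|_2^2=-\int_\T\tau\cdot\partial_tv\le-\frac\nu2\|\tau\|_2^2+C\nu\|\tau\|_2\big(1+\|\tau\|_2\big)^{1/2}\le C\nu\,.
\]
For small $\nu$, this estimate and \eqref{eq:improved} make all inequalities in \eqref{eq:bootstrap} strict. Thus $T_\nu=T$.

The family $m^\nu$ is bounded in $L^\infty(0,T;H^1)\cap W^{1,\infty}(0,T;H^{-1})$, so it is precompact in $C([0,T]\times\T)$. By \eqref{eq:polar} and \eqref{eq:improved}, every limit has the form $\varrho\,\tilde u(t/\varrho,x)$. Here $\tilde u$ is sphere valued, bounded in $H^1$, and a weak solution to \eqref{eq:SME} with datum $u_0$. Extend it by $u$ to negative times.

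We use a result of R.~L.~Jerrard and D.~Smets \cite[Theorem 1]{JS}: if a solution in $C_tH^3$ and a weak solution in $L^\infty_tH^{1/2}$ have the same datum, then they differ by a translation that is continuous in time. Thus $\tilde u(t,x)=u(t,x+y(t))$ with $y$ continuous. If $u_0$ is constant, we are done. Otherwise $u(t)$ is never constant, by conservation of energy. Near any given time, some Fourier coefficient $a(t)$ of a component of $u$, of order $n\ne0$, does not vanish. Since $u$ and $\tilde u$ both solve \eqref{eq:SME}, we have $(e^{2\pi\mathrm iny}a)'=e^{2\pi\mathrm iny}a'$. Hence $y$ is constant, so $\tilde u$ is smooth and equals $u$. This completes the proof.

\appendix
\section{A regularity lemma.}\label{sec:app}
The following criterion is due to M.~Giaquinta and E.~Giusti \cite{GG}. We include the argument because we need it up to the final time. Let $m$ be a smooth solution to \eqref{eq:quasi} on $[0,T)\times\R$ with $|m|\le1$. For $R^2<t\le T$, set $Q_R(t,x):=(t-R^2,t)\times(x-R,x+R)$ and
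\[
U(t,x;R):=\min_{\xi\in\R^3}\frac1{2R^3}\int_{Q_R(t,x)}|m-\xi|^2\,.
\]

\begin{lemma}\label{lem:epsilon}
There is $\varepsilon=\varepsilon(\nu)>0$ with the following property. If $U(T,x_0;R)<\varepsilon$ for some $R$, then $m$ is uniformly H\"older continuous on $Q_r(T,x_0)$ for some $r>0$.
\end{lemma}
\begin{proof}
We claim that there are $\varepsilon>0$ and $\vartheta\in(0,\frac14)$ such that
\[
U(t,x;R)<\varepsilon\quad\Longrightarrow\quad U(t,x;\vartheta R)\le\tfrac12U(t,x;R)\,.
\]
Suppose that this fails for a given $\vartheta$ and every $\varepsilon$. After rescaling, we obtain solutions $m_n$ on $Q_1=Q_1(0,0)$ that violate the conclusion, with means $\xi_n\to\xi$ and excesses $U_n\to0$. The functions $v_n:=U_n^{-1/2}(m_n-\xi_n)$ have mean square $1$ and solve $\partial_tv_n=\partial_x(B(m_n)\partial_xv_n)$. The matrices $B(m_n)$ are uniformly bounded and elliptic, and they converge to $B(\xi)$ in measure.

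By Caccioppoli's inequality, $\partial_xv_n$ is bounded in $L^2(Q_{1/2})$. By the Aubin--Lions lemma, a subsequence of $v_n$ converges in $L^2(Q_{1/2})$ to a solution of $\partial_tv=B(\xi)\partial_x^2v$. Interior estimates for this system with constant coefficients bound the excess of $v$ on $Q_\vartheta$ by $C(\nu)\vartheta^2$. This is a contradiction if $C(\nu)\vartheta^2<\frac12$, and the claim follows.

The inequality $U(t,x;R)<\varepsilon$ persists for $(t,x)$ near $(T,x_0)$ with $t\le T$. Iterating the claim gives $U(t,x;r)\le Cr^{2\alpha}$ at all these points, for all $r\le R$ and some $\alpha>0$. Campanato's criterion gives the H\"older continuity.
\end{proof}

\end{document}
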